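# Good lattice points beyond the Korobov–Bakhvalov bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical averaging argument gives rank-1 lattice rules with $N$ points in dimension $d$ whose Zaremba index is $\gg N/(\log N)^{d-1}$. For every $d\ge3$ we lower the exponent to $d-2+1/d+\delta$, for almost all $N$ and almost all primes $N$. The same rules improve Bakhvalov's 1959 error bound by a power of $\log N$, for all orders of smoothness at once. The proof fixes a generating vector, varies the modulus, and feeds the resulting mixing estimate into a one-sided local lemma.

## 1. Introduction

The lattice rule with modulus $N$ and generating vector $z\in\mathbb Z^d$ averages a function over the points $\{kz/N\}$, $1\le k\le N$. Put
$$\Lambda(N,z)=\{h\in\mathbb Z^d: z\cdot h\equiv0 \bmod N\},\qquad \Pi(h)=\prod_{i}\max(1,|h_i|).$$
The two standard measures of its quality are
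$$\rho(N,z)=\min_{0\ne h\in\Lambda(N,z)}\Pi(h),\qquad P_\gamma(N,z)=\sum_{0\ne h\in\Lambda(N,z)}\Pi(h)^{-\gamma}\quad(\gamma>1).$$
The first is the Zaremba index. The worst-case error in the Korobov–Hilbert space of smoothness $\alpha>1/2$ is $e_\alpha(N,z)\asymp P_{2\alpha}(N,z)^{1/2}$. Nuyens and Suzuki [19] showed that $e_\alpha$ also controls scaled lattice rules on $\mathbb R^d$. The power $N^{-\alpha}$ in these bounds is optimal, so the remaining question in fixed dimension is the power of $\log N$.

### Previous results

Korobov [16] and Hlawka [12] introduced these rules. For prime $N$, Bakhvalov [2] obtained vectors with
$$\rho\gg \frac N{(\log N)^{d-1}},\qquad P_\gamma\ll\frac{(\log N)^{\gamma(d-1)}}{N^\gamma}.\tag{1}$$
Zaremba [23] extended the first bound to all $N$. Sharygin [21] proved the lower bound $P_\gamma\gg N^{-\gamma}(\log N)^{d-1}$. Other constructions, such as Frolov's, attain optimal orders in Sobolev spaces [7], but they are not rank-1 lattice rules.

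The $d$-dimensional form of Zaremba's conjecture asks for $\rho\gg N/(\log N)^{d-2}$ (cf. [18, Ch. 5]). For $d=2$ this holds for Fibonacci lattices. It was proved for almost all $N$ by Bourgain and Kontorovich [3], and for all $N$ in recent preprints of Shkredov [22] and Zhang [24].

For $d\ge3$, to my knowledge, neither exponent in (1) has been lowered, even along a sequence of moduli. Later work on these lattices includes [4, 13]; I have not been able to consult the note [13]. The recent paper [14] records the averaging bound for the transposed problem and shows that it is the order attained by a typical vector. Badziahin [1] and Fregoli–Kleinbock [10] save almost one logarithm in the analogous problem for real vectors, where there is no integrality constraint.

### New results

Put
$$\beta=d-2+\frac1d=\frac{(d-1)^2}{d}.$$

**Theorem 1.** *Let $d\ge3$ and $\delta>0$. For all but $O_{d,\delta}\big(X\exp(-(\log X)^{1-1/d})\big)$ integers $N\le X$ there is $z\in((\mathbb Z/N)^\times)^d$ such that*
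$$\rho(N,z)\gg_{d,\delta}\frac N{(\log N)^{\beta+\delta}}$$
*and, simultaneously for all $\gamma>1$,*
$$P_\gamma(N,z)\ll_{d,\delta,\gamma}\frac{(\log N)^{d-1+(\gamma-1)\beta+\gamma\delta}}{N^\gamma}.$$

The exceptional set is so small that the theorem applies to almost all primes. Up to $\delta$, the gap to the conjectured exponent $d-2$ shrinks from $1$ to $1/d$.

**Corollary 2.** *Let $\theta=\alpha(d-1)-(\alpha-\frac12)(1-\frac1d)+\alpha\delta$. The rules of Theorem 1 satisfy $e_\alpha\ll N^{-\alpha}(\log N)^\theta$ for every $\alpha>1/2$.*

*Scale them as in [19], and apply them to the integrands on $\mathbb R^d$ considered there, of integer smoothness $\alpha$ and decay $\exp(-b|x|^\kappa)$. Then the error is*
$$O\big(N^{-\alpha}(\log N)^{\theta+(\alpha+1/2)d/\kappa}\big).$$
*The bound in [19] has $\alpha d$ in place of $\theta$.*

*Proof.* For the first claim take $\gamma=2\alpha$. On the box $[-a,a]^d$ with $ba^\kappa=\alpha\log N$, the estimates of [19, §4] bound the truncation and projection errors by $O(a^{\alpha d}N^{-\alpha})$ and the cubature error by $O(a^{(\alpha+1/2)d}e_\alpha)$. ∎

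For $d=3$, up to $\delta$, the exponent for $\rho$ drops from $2$ to $4/3$, and that for $e_\alpha$ from $2\alpha$ to $(4\alpha+1)/3$. We do not reach the exponent $d-2$ or every $N$, and the proof gives no fast construction.

### Method

The hyperbolic cross is covered by about $(\log N)^{d-1}$ dyadic boxes, and we want $\Lambda(N,z)\setminus\{0\}$ to miss all of them. Beyond the range of (1), a random lattice is expected to hit many boxes, so we need independence between these events.

It comes from the move $N\mapsto N+sz_j$. For a suitably short generating vector, this move hardly affects the boxes that are relatively long in direction $j$. The Cauchy–Schwarz inequality then decouples any box from all distant boxes whose longest side is no longer than its own.

The use of local-lemma reasoning [8] in Diophantine problems goes back to Peres and Schlag [20]. Section 5 uses Weil's bound to estimate a Gowers-type norm, as in [9].

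### Standard tools

Write $e(x)=e^{2\pi ix}$ and let $|\cdot|$ be the sup norm. Let $\varphi$ and $\tau$ be the Euler and divisor functions.

**(T1) Geometry of numbers** [5]. If $\lambda\ge1$ and the dual of a lattice $L\subset\mathbb R^d$ has no nonzero vector shorter than $\lambda$, then every unit cube contains $(1+O(1/\lambda))/\det L$ points of $L$. Indeed, by transference $L$ has a basis of vectors of length $O(1/\lambda)$.

**(T2) Box norms** [11, App. B]. On a product of $k$ probability spaces put
$$\|\psi\|_\square^{2^k}=\mathbb E_{x^0,x^1}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\psi(x^\omega).$$
Here $x^\omega=(x_i^{\omega_i})_i$, $|\omega|=\sum\omega_i$, and $\mathcal C$ is complex conjugation. If $|F_i|\le1$ and $F_i$ does not depend on $x_i$, then $|\mathbb E\,\psi\prod F_i|\le\|\psi\|_\square$. Also
$$\Big|\mathbb E\prod_\omega\mathcal C^{|\omega|}\psi_\omega(x^\omega)\Big|\le\prod_\omega\|\psi_\omega\|_\square.$$

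**(T3) Large sieve** [15, Ch. 7]. If $\xi$ runs over distinct fractions modulo 1 with denominator at most $V$, the mean square of $\sum c_\xi e(\xi N)$ over $M<N\le2M$ is $\ll(1+V^2/M)\sum|c_\xi|^2$.

**(T4) Weil's bound** [17]. If $f\in\mathbb F_p(t)$ has bounded degree and a simple pole, then $\sum_te(f(t)/p)\ll\sqrt p$, the poles being omitted.

**(T5) Tempered representations** [6]. Let $\pi$ be a tempered unitary representation of $\mathrm{SL}_2(\mathbb R)$, let $\mathsf n_t=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$, and let $Y$ generate $\mathrm{SO}(2)$. Then
$$|\langle\pi(\mathsf n_t)v,v\rangle|\ll(1+|t|)^{-1/2}(\|v\|+\|Yv\|)^2.$$

## 2. Boxes and the mixing estimate

Assume $\delta<1/2$ and put $r=d-1$. Let $n$ be a large integer, let $M=2^n$, and consider $N\in(M,2M]$. Let $\varepsilon\asymp n^{-\beta-\delta}$ be a power of $2$, and put
$$\Delta=\{u\in\mathbb Z_{\ge0}^d:2^{u_1+\dots+u_d}=\varepsilon M\},\qquad \#\Delta\ll n^{d-1}.$$
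For $u\in\Delta$ and any lattice $L\subset\mathbb R^d$ define
$$\Pi_u(h)=\prod_i\max(1,2^{-u_i}|h_i|),\qquad g_u(L)=\min\Big(1,\frac2{\min_{0\ne h\in L}\Pi_u(h)}\Big),\qquad f_u=1-g_u.$$
Write $f_S=\prod_{u\in S}f_u$. Let $\mathbb E_N$ denote the average over $\Lambda(N,z)$ with $z$ uniform in $((\mathbb Z/N)^\times)^d$.

**Lemma 3.** *If all $A_i\ge1$, the probability that $\Lambda(N,z)$ has a nonzero vector with $|h_i|\le A_i$ for all $i$ is $\ll(\log n)^{d+1}A_1\cdots A_d/N$. Moreover, $\mathbb E_Ng_u\ll\varepsilon(\log n)^{2d+1}$.*

*Proof.* We may assume all $A_i<N$. Such a vector then has at least two nonzero coordinates. A given $h$ lies in the lattice with probability at most $(N/\varphi(N))^d\gcd(h,N)/N$. The number of relevant $h$ divisible by $k$ is $\ll k^{-2}\prod A_i$. Both $N/\varphi(N)$ and $\sum_{k\mid N}1/k$ are $O(\log n)$, and the first claim follows.

The set $\{\Pi_u\le2^j\}$ is covered by $O(j^{d-1})$ such boxes, each of volume $O(2^j\varepsilon M)$. Also $g_u\le\sum_{j\ge1}2^{2-j}\mathbf 1[\min\Pi_u\le2^j]$. Use the first claim when $2^j\le1/\varepsilon$, and the trivial bound otherwise. ∎

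For a matrix $G$ put $\|G\|_u=\max_{i,k}|G_{ik}|2^{u_k-u_i}$. Call a function $\Phi$ on lattices *$(u,A)$-Lipschitz* if
$$|\Phi((I+G)L)-\Phi(L)|\le A\|G\|_u$$
whenever $I+G$ is invertible.

The function $g_u$ is $(u,O(1))$-Lipschitz. Indeed, with $t=\|G\|_u$,
$$\Pi_u((I+G)h)\le\Pi_u(h)\,(1+dt\,\Pi_u(h))^d,$$
so $1/\Pi_u$ decreases by at most $d^2t$. For small $t$ the same applies to the inverse matrix, and for large $t$ there is nothing to prove. It follows that $g_v$ is $(u,O(4^{|u-v|}))$-Lipschitz.

Write $D_x=\operatorname{diag}(x,1,\dots,1)$.

**Proposition 4 (mixing).** *There is $C_1=C_1(d)\ge1$ with the following property. Let $u\in\Delta$ and $n^d\le A\le2^{n/\log n}$. Then there is a probability measure $\nu$ on lattices of covolume one such that*
$$\frac1M\sum_{M<N\le2M}\big|\mathbb E_N[F\cdot(\Phi-p(N))]\big|\ll\frac1A,\qquad p(N)=\int\Phi(D_NL)\,d\nu(L),$$
*whenever the following hold:*

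- *$\Phi$ is $(u,A)$-Lipschitz with values in $[0,1]$;*
- *$F$ is a product of factors $f_v$ or $g_v$ over distinct $v\in\Delta$ satisfying $\max_i v_i\le\max_i u_i$ and $|v-u|\ge C_1\log_2A$.*

We prove this in Sections 4–7.

## 3. Proof of Theorem 1

Set
$$w=n^{1-1/d},\qquad\eta=n^{-\beta-\delta/2},\qquad\vartheta=n^{-\delta/5}.$$
Fix $m=m(d,\delta)$ with $\vartheta^m\le n^{-2d}$, and put $\ell_i=(3C_1)^iw$ for $0\le i\le m$. Let $B_i(u)=\{v\in\Delta:|v-u|\le\ell_i\}$. By Lemma 3, and since $w^{d-1}=n^\beta$,
$$\mathbb E_Ng_u\le\eta,\qquad \eta\,\#B_m(u)=o(\vartheta^2),\qquad\eta\,\#\Delta=o(w).\tag{2}$$
Fix a total order $\preceq$ on $\Delta$ along which $\max_i u_i$ is nondecreasing.

It suffices to show that every set $\mathcal N\subset(M,2M]$ of at least $Me^{-w}$ integers contains a modulus with the required properties. Summing over $n$ then gives the bound on the exceptional set.

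Pass to a subset of $\mathcal N$ that has at least $Me^{-w}n^{-O(1)}$ elements and lies in an interval of length $M\vartheta^mn^{-d}$. In this section $\mathbb E$ denotes the average of $\mathbb E_N$ over that subset.

Let $u\in\Delta$ and $i<m$. Let $\Phi$ be a product of factors $1-f_S$ with disjoint $S\subset B_i(u)$. Let $F$ be a product of factors $f_v$ or $g_v$ over distinct $v\preceq u$ outside $B_{i+1}(u)$. Then
$$|\mathbb E[\Phi F]-\mathbb E\Phi\;\mathbb EF|\le\vartheta^m\,\mathbb EF+e^{-w}.\tag{3}$$
To see this, apply Proposition 4 with $A=8^{\ell_i}$ to $F$ and to the empty product. The resulting error is at most $8^{-w}e^wn^{O(1)}=o(e^{-w})$. For diagonal $G$ the norm $\|G\|_v$ does not depend on $v$. So $p(N)$ varies by $O(\#\Delta\,\vartheta^mn^{-d})=o(\vartheta^m)$ on our interval.

The usual local lemma does not apply, because (3) says nothing about points later than $u$. We remove such points by proving decay of correlations. Put
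$$Z(S)=\mathbb Ef_S,\qquad t_v(S)=\mathbb E[g_vf_S]/Z(S).$$

**Lemma 5.** *For all $S\subset\Delta$ and $v\in\Delta\setminus S$ we have $Z(S)>0$ and $t_v(S)\le4\eta$.*

*Proof.* We use induction on $\#S$. The induction hypothesis gives
$$Z(S')\ge(1-4\eta)^{\#(S'\setminus S'')}Z(S'')\qquad(S''\subset S'\subset S).$$
By (2), $Z(S')\ge e^{-w/2}$, and deleting from $S'$ any subset of a ball $B_m(u)$ at most doubles $Z(S')$.

*Claim.* Suppose the last element $u$ of $S'\subset S$ satisfies $u\succ v$ and $|u-v|>\ell_m$. Then
$$|t_v(S')-t_v(S'\setminus B_0(u))|\ll\vartheta^m.$$

Put $S_{-1}=S'$, and for $0\le i\le m$ put $S_i=S'\setminus B_i(u)$ and $b_i=1-f_{S_{i-1}\setminus S_i}$. Write $t_i=t_v(S_i)$. For $-1\le k<i\le m$ we have
$$\mathbb E[b_{k+1}\cdots b_{i-1}]\ll\vartheta^{i-k-1}.\tag{4}$$
Indeed, keep every second factor, starting with the first, and bound each by the sum of $g_{v'}$ over its shell. A product of $j$ such terms has mean $O(\eta^j)$, as we see by applying (3) repeatedly to its innermost factor. Now (4) follows from (2).

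Iterating $f_{S_{i-1}}=f_{S_i}-b_if_{S_i}$ gives
$$f_{S_k}=\sum_{i=k+1}^m(-1)^{i-k-1}b_{k+1}\cdots b_{i-1}f_{S_i}+(-1)^{m-k}b_{k+1}\cdots b_mf_{S_m}.$$
Multiply by $g_v-t_{k+1}$ and take means. The left side becomes $(t_k-t_{k+1})Z(S_k)$, and the term $i=k+1$ vanishes. In the final term use $|b_m(g_v-t_{k+1})|\le1$. Then (3), (4) and $Z(S_i)\le2Z(S_k)$ give
$$|t_k-t_{k+1}|\ll\sum_{i=k+2}^m\vartheta^{i-k-1}|t_i-t_{k+1}|+\vartheta^{m-k-1}.$$
Downward induction from $k=m-1$ yields $|t_k-t_{k+1}|\ll\vartheta^{m-k-1}$. The case $k=-1$ is the claim.

Now let $S'=S\setminus B_m(v)$, so that $t_v(S)\le2t_v(S')$. Apply the claim at most $\#\Delta$ times, until we reach a set $S''\subset S'$ all of whose elements precede $v$. By (3), centred at $v$, we have $t_v(S'')\le\eta+\vartheta^m+e^{-w/2}$. Hence
$$t_v(S)\le2\big(\eta+O(\#\Delta\,\vartheta^m)\big)\le4\eta.\qquad∎$$

Lemma 5 gives $Z(\Delta)\ge(1-4\eta)^{\#\Delta}\ge e^{-w}$. So for some $N\in\mathcal N$ and some $z$, the lattice $\Lambda=\Lambda(N,z)$ satisfies
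$$g_u(\Lambda)<1\quad\text{for all }u\in\Delta,\qquad\sum_{u\in\Delta}g_u(\Lambda)\le w.$$

For $0\ne h\in\Lambda$ put $a_i=\lceil\log_2\max(1,|h_i|)\rceil$, and define $j$ by $2^{\sum a_i}=2^j\varepsilon M$. Then $\Pi(h)\ge2^{j-d}\varepsilon M$. If $j\le0$, some $u\in\Delta$ has $u\ge a$ coordinatewise, and $g_u(\Lambda)=1$. Thus $j\ge1$, which proves the bound on $\rho$.

For each occurring $a$ choose $u\in\Delta$ with $u\le a$, and put $\mu=\min_{\Lambda\setminus0}\Pi_u=2/g_u(\Lambda)$. Then $2<\mu\le2^j$. Choose an integer vector $a'$ with $u\le a'\le a$ and $\mu/2\le2^{\sum(a'_i-u_i)}<\mu$.

The box $|h_i|\le2^{a_i}$ is covered by $O(2^j/\mu)$ boxes with sides $2^{a_i'}$. Each contains at most one point of $\Lambda$, since a difference of two points would have $\Pi_u<\mu$. For given $j$, each $u$ is chosen $O(j^{d-1})$ times. Therefore
$$P_\gamma\ll\sum_{j\ge1}(2^j\varepsilon M)^{-\gamma}\,2^jj^{d-1}\sum_ug_u(\Lambda)\ll(\varepsilon M)^{-\gamma}w.$$
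Since $w=n^{d-1-\beta}$, this proves Theorem 1, assuming Proposition 4.

## 4. Varying the modulus

We now prove Proposition 4. From here on, $C$ and $c$ denote positive constants depending only on $d$, which may change from line to line.

By symmetry assume $u_1=\max_iu_i$. Indices $j$ run over $2,\dots,d$, and $h'=(h_2,\dots,h_d)$. Let $K$ be a power of two, to be chosen in Section 7, with $A^{6}\le K\le A^{C}$. Thus $K=M^{o(1)}$. Put
$$H_i=2^{u_i},\qquad B=\prod_jH_j,\qquad Q=K^{3d}B,\qquad Y_j=\frac M{K^2H_j},\qquad R=\frac{QH_1}M=\varepsilon K^{3d}.$$
Then $H_1\ge(\varepsilon M)^{1/d}$, $Q\le M/K$, $R\ge K^8$ and $RB=\varepsilon Q$.

Let $\mathbb E^*$ denote the average over integers $N\in(M,2M]$, $q\in(Q,2Q]$ and $y_j\in[1,Y_j]$. We first show that the short generating vectors $(q,y)$ represent our lattices evenly.

**Lemma 6.** *For any function $X(N,\Lambda)$ with $|X|\le1$,*
$$\frac1M\sum_N\Big(\frac{\varphi(N)}N\Big)^d\mathbb E_NX=\mathbb E^*\big[\mathbf 1_{(qy_2\cdots y_d,N)=1}\,X(N,\Lambda(N,(q,y)))\big]+O(nK^{-1/2}).$$

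*Proof.* Fix $N$ and let $a$ be uniform in $(\mathbb Z/N)^r$. Let $c(a)$ count the pairs $(q,y)$ in our box with $(q,N)=1$ and $y\equiv qa$. Put $V=Q\prod Y_j/N^r$. For such pairs $\Lambda(N,(q,y))=\Lambda(N,(1,a))$. Since $\tau(N)$ has mean $O(n)$, it suffices to prove
$$\mathbb E_a|c(a)/V-\varphi(N)/N|\ll\tau(N)K^{-1/2}.\tag{5}$$

Call $a$ exceptional if $\Lambda(N,(1,a))$ has a nonzero vector with $|h_1|\le KN/Q$ and $|h_j|\le KN/Y_j$ for all $j$. Such a vector has $h'\ne0$, and it belongs to the lattice with probability at most $\gcd(h',N)/N$. So the exceptional $a$ have probability
$$\ll\tau(N)K^d/V\ll\tau(N)K^{-2}.$$

Write $c=\sum_{k\mid N}\mu(k)c_k$, where $\mu$ is the Möbius function and $c_k$ counts the pairs with $k\mid q$ and $y\equiv qa$. The lattice $\{y\equiv qa\}$ has dual $N^{-1}\Lambda(N,(1,a))$, and the condition $k\mid q$ cuts out a sublattice of index $k$. For nonexceptional $a$ and $k\le\sqrt K$, (T1) gives $c_k=(V/k)(1+O(k/K))$.

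For every $k$ we have $\mathbb E_ac_k\le2V/k$, because $qa_j\bmod N$ lies in $[1,Y_j]$ with probability at most $Y_j/N$. This proves (5) with the average restricted to nonexceptional $a$. Finally, $\mathbb E_ac/V=\varphi(N)/N+O(\tau(N)/Q)$, so the exceptional $a$ contribute $O(\tau(N)K^{-1/2})$ as well. ∎

### Exchanging $q$ and $N$

Define
$$L(q,y,t)=\{(m,h')\in\mathbb Z^d:mt\equiv y\cdot h'\bmod q\}.$$
Its determinant divides $q$, and equals $q$ if $(t,q)=1$. The equation $qh_1+y\cdot h'=mN$ shows that
$$\Lambda(N,(q,y))=(I+G)D_{N/q}L(q,y,N).\tag{6}$$
Here the only nonzero entries of $G$ are $G_{1j}=-y_j/q$, so $\|G\|_u\le1/K$.

Split $(M,2M]$ into $\lceil A^3\rceil$ equal intervals. For the interval starting at $N_0$ put
$$\Phi^*(L)=\Phi(D_{N_0/\det L}L)-p(N_0).$$
If $N$ lies in this interval and $(q,N)=1$, then (6) gives
$$\Phi(\Lambda(N,(q,y)))-p(N)=\Phi^*(L(q,y,N))+O(A^{-2}).$$

Let $F^*(N,q,y)=F(\Lambda(N,(q,y)))\prod_j\mathbf 1_{(y_j,N)=1}$. For functions $\psi_q(y,t)$ of residues modulo $q$, with $|\psi_q|\le1$, define
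$$\mathcal T(\psi)=\sup_{|b|,|b'|\le1}\big|\mathbb E^*[\,b(N)\,b'(q)\,F^*(N,q,y)\,\psi_q(y,N)\,]\big|.$$
We identify a function on lattices with the $\psi$ obtained by evaluating it at $L(q,y,t)$. Since $(N/\varphi(N))^d\ll A$, Lemma 6 reduces Proposition 4 to proving, for each $N_0$,
$$\mathcal T(\mathbf 1_{(t,q)=1}\Phi^*)\ll A^{-5}.\tag{7}$$

### Removing $F$

Let $s_j^0,s_j^1$ be independent uniform integers in $[1,KH_j]$. Put
$$\Psi_q(t)=\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}\psi_q(y,t+y\cdot s^\omega),$$
$$U(\psi)=\mathbb E_{q,y,s^0,s^1}\max_{a}\big|\mathbb E_{t\bmod q}\Psi_q(t)e(at/q)\big|.$$

**Lemma 7.** *If $A^{C_1/r}\ge K^{3d+2}$, then $\mathcal T(\psi)\ll AK^{-c}+U(\psi)^c$.*

*Proof.* Write $z=(q,y)$. For all positive integers $N$ and $s$,
$$\Lambda(N+sz_j,z)=\Big(I+\frac sN\,e_jz^{\mathsf T}\Big)\Lambda(N,z).\tag{8}$$
This holds because $z\cdot h=mN$ is equivalent to $z\cdot(h+sme_j)=m(N+sz_j)$.

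Let $v$ index a factor of $F$, and put $x=v-u$. Then $x_1\le0$ and $\sum x_i=0$. So a largest coordinate $x_j$ has $j\ge2$ and $x_j-x_1\ge|x|/r$. Assign $v$ to this $j$.

For $N>M$ and $s\le KH_j$, the matrix $G=se_jz^{\mathsf T}/N$ satisfies
$$\|G\|_v\le\max\Big(2KR\,2^{x_1-x_j},\ \max_{k\ge2}K^{-1}2^{x_k-x_j}\Big)\le2/K.$$
Let $F_j$ be the product of $\mathbf 1_{(y_j,N)=1}$ and the factors assigned to $j$. Then $F^*=\prod F_j$. By (8), $F_j$ changes by $O(A/K)$ when $N$ is replaced by $N+sy_j$.

Extend $b$ by zero, replace $N$ by $N+y\cdot s$, and average over $s_j\in[1,KH_j]$. This costs $O(1/K)$, since $y\cdot s\le rM/K$.

For fixed $N$ and $y$, consider the $d$ variables $q,s_2,\dots,s_d$. The factor $b(N+y\cdot s)$ does not depend on $q$, and $b'(q)$ does not depend on $s_2$. Up to $O(A/K)$, the factor $F_j$ does not depend on $s_j$. So (T2) and Hölder's inequality give
$$\mathcal T(\psi)\ll A/K+\big(\mathbb E_{N,y,s^0,s^1}|\mathbb E_q\Psi_q(N)|^2\big)^{2^{-d}}.$$

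Expand each $\Psi_q$ in a Fourier series, and let $E\ge1$. There are at most $E^2$ frequencies with reduced denominator at most $E$. A frequency with denominator in $(V,2V]$ occurs for a proportion at most $2/V$ of the $q$. By Cauchy–Schwarz and Parseval, the coefficients of $\mathbb E_q\Psi_q$ at those frequencies therefore have square sum at most $2/V$.

Apply (T3) and sum over dyadic $V$ between $E$ and $2Q$:
$$\mathbb E_{N,y,s^0,s^1}|\mathbb E_q\Psi_q(N)|\ll E^2U(\psi)+E^{-1/2}+(Q/M)^{1/2}.$$
Now use $|\Psi_q|\le1$ and optimize $E$. ∎

We prove (7) in two cases. Lemma 7 is used in both, and its hypothesis is arranged in Section 7.

## 5. The case where $H_2,\dots,H_d$ are all small

Suppose $B=M^{o(1)}$. We show that
$$\mathcal T(\mathbf 1_{(t,q)=1}\Phi^*)\ll A^{-5}+(AB)^CK^{-c}.\tag{9}$$

For $\xi\in\mathbb T^r$ let $L_\xi=\{(m+\xi\cdot h',h'):(m,h')\in\mathbb Z^d\}$. Take $\nu$ to be the law of $L_\xi$ for uniform $\xi$. If $t$ has an inverse $\bar t$ modulo $q$, then $D_{1/q}L(q,y,t)=L_{\bar ty/q}$.

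The function $\xi\mapsto\Phi(D_{N_0}L_\xi)-p(N_0)$ has mean zero and Lipschitz constant $O(AB^2/\varepsilon)$. Its Fejér mean of some order $Z\le(AB)^C$ approximates it uniformly within $A^{-5}$. By Lemma 7, it suffices to show $U(\psi)\ll(Z/K)^{1/4}$ for
$$\psi_q(y,t)=\mathbf 1_{(t,q)=1}\,e(\bar t\,k\cdot y/q),\qquad k\in\mathbb Z^r,\quad0<|k|\le Z.$$

Since $Y_j\ge2Q$, we may take $y$ uniform modulo $q$ at the cost of a constant factor. Choose a nonzero coordinate $k_{j_0}$ and put $E=k_{j_0}\prod_j(s_j^0-s_j^1)$. Outside an event of probability $O(K^{-1/2})$, we have $E\ne0$ and the squarefull part of $q$ is at most $K$. As $|E|\le ZK^rB$, the primes $p$ with $p\,\|\,q$ and $p\nmid E$ then have product at least $K/Z$.

The Fourier coefficients of $\Psi_q$ factor over the prime powers dividing $q$, and every factor has modulus at most one. At one of the primes just described, the phase is a linear function plus a unit multiple of
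$$(k\cdot y)\sum_\omega\frac{(-1)^{|\omega|}}{t+y\cdot s^\omega}.$$
For all but a proportion $O(1/p)$ of $y$ modulo $p$, we have $k\cdot y\ne0$ and the poles are distinct. Then (T4) bounds the factor by $O(p^{-1/2})$, uniformly in the linear term.

The residues of $y$ at different primes are independent. So the mean over $y$ of the largest Fourier coefficient is at most $\prod_pCp^{-1/2}\ll(Z/K)^{1/4}$. This proves (9).

## 6. The case where one of $H_2,\dots,H_d$ is large

We show that, for a different choice of $\nu$,
$$\mathcal T(\mathbf 1_{(t,q)=1}\Phi^*)\ll A^{-5}+A^CK^{-c}+K^CH_2^{-c}.\tag{10}$$
We may assume $H_2\ge R$, since otherwise this is trivial.

Let $\mathcal X$ be the set of lattices in $\mathbb R^2\times\mathbb Z^{d-2}$ that project onto $\mathbb Z^{d-2}$. Such a lattice is determined by $L'=L\cap\mathbb R^2$ and by its fibres over $e_3,\dots,e_d$, which are points of $\mathbb R^2/L'$. Define $\nu$ by taking $L'$ Haar-random of covolume one and the fibres independent and uniform. Put $\nu_x=(D_x)_*\nu$.

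Let $u^*=(\log_2R,u_2,\dots,u_d)$. *Normalized coordinates* are obtained by dividing the $i$th coordinate by $2^{u_i^*}$. Let $\lambda(L)$ be the length of a shortest nonzero vector of $L$ in these coordinates.

### Cutoffs

Let $K_0=K^{c_0}$, where $c_0>0$ is small and is fixed at the end of this section. Let $\chi(L)$ be $0$ for $\lambda(L)\le1/K_0$, be $1$ for $\lambda(L)\ge2/K_0$, and be linear in $\log\lambda(L)$ in between. Let $\chi'$ be a fixed Lipschitz function with values in $[0,1]$, equal to $1$ on $[1,2]$ and supported in $[1/2,4]$. Put
$$\Theta(L)=\Phi^*(L)\,\chi(L)\,\chi'(\det L/Q)\,\mathbf 1_{\mathcal X}(L).$$
Then $|\Theta|\le1$, and $\Theta$ is $(u^*,O(A))$-Lipschitz for matrices $G$ supported in the first two rows. It is supported in
$$\mathcal K=\{L:\lambda(L)\ge1/K_0,\ \det L\le4Q\}.$$

If $(q,N)=1$, then $L(q,y,N)$ lies in $\mathcal X$ and has determinant $q$. If moreover $\chi\ne1$ there, then by (6) the lattice $\Lambda(N,(q,y))$ has a nonzero vector with $|h_i|\ll H_i/K_0$ for all $i$. Lemmas 3 and 6 bound the contribution of this event by $O(A/K_0)$.

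Next write $\mathbf 1_{(q,N)=1}=\sum_{k\mid q,\,k\mid N}\mu(k)$. The terms with $k>A^5$ contribute $O(A^{-5})$. Each of the others can be absorbed into $b$ and $b'$. Hence
$$\mathcal T(\mathbf 1_{(t,q)=1}\Phi^*)\ll A^{-5}+A/K_0+A^5\,\mathcal T(\Theta).$$
By Lemma 7, it remains to prove
$$U(\Theta)^4\ll A^CK^{-c}+K^C/H_2.\tag{11}$$

### Making rows continuous

For $J\subset\{1,2\}$, consider invertible matrices whose rows in $J$ are real and whose other rows are integral. Give them the product of Lebesgue and counting measure. Let $\mu_J$ be the quotient measure on the lattices $X\mathbb Z^d$, under the right action of $\mathrm{GL}_d(\mathbb Z)$. Thus $\mu_\varnothing$ counts the sublattices of $\mathbb Z^d$.

Using block triangular bases, we see that on $\mathcal X$
$$\mu_{\{1,2\}}=\mathrm{const}\cdot\int_0^\infty\nu_x\,x^{d-1}dx.\tag{12}$$
The upper $2\times2$ block contributes $x\,dx$, and each of the $d-2$ fibres contributes a factor $x$.

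**Lemma 8.** *We have $\mu_J(\mathcal K)\ll(AK_0)^CQ^d$. Let $i\in\{1,2\}\setminus J$ and $A'\ge1$. Let $\Xi$ be a function on lattices in $\mathbb R^2\times\mathbb Z^{d-2}$ that is bounded by $1$, supported in $\mathcal K$, and $(u^*,A')$-Lipschitz for $G$ supported in row $i$. Then*
$$\Big|\int\Xi\,d\mu_J-\int\Xi\,d\mu_{J\cup\{i\}}\Big|\ll(AK_0)^CA'\,2^{-u_i^*}Q^d.$$

*Proof.* Write $\tilde X$ for a basis matrix $X$ in normalized coordinates. Lattices in $\mathcal K$ have normalized covolume between $cK_0^{-d}$ and $4/\varepsilon\le4A$. By Minkowski's theorems, each has a basis with $|\tilde X|\le Z$, where $Z=(AK_0)^C$.

Let $\zeta_0(X)\in[0,1]$ be $1$-Lipschitz in $\tilde X$, equal to $1$ for $|\tilde X|\le Z$ and to $0$ for $|\tilde X|\ge2Z$. Put
$$\zeta(X)=\zeta_0(X)\Big/\max\Big(1,\sum_{\gamma\in\mathrm{GL}_d(\mathbb Z)}\zeta_0(X\gamma)\Big).$$
This function sums to one over the bases of each $L\in\mathcal K$. Both integrals therefore unfold to integrals of $\zeta(X)\Xi(X\mathbb Z^d)$ over a box of matrices of measure $O(Z^C(RB)^d)$. Since $RB\le Q$, the same unfolding proves the first claim.

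Near the support of the integrand, $|\tilde X^{-1}|\ll Z^C$. So only $O(Z^C)$ matrices $\gamma$ contribute, each of size $O(Z^C)$. Changing the entries of row $i$ by at most one multiplies $X$ on the left by $I+G$, where $G$ is supported in row $i$ and $\|G\|_{u^*}\ll Z^C2^{-u_i^*}$. The integrand thus changes by $O(Z^CA'2^{-u_i^*})$. Comparing the sum over row $i$ with the integral finishes the proof. ∎

### Proof of (11)

For $s\in\mathbb R^r$ let $T_s(m,h')=(m,h'+ms)$. For integer $s$,
$$L(q,y,t+y\cdot s)=T_sL(q,y,t).$$
Put $k=d+1$ and $(j_1,\dots,j_k)=(2,2,2,3,\dots,d)$. Call an error *negligible* if it is $O((AK_0)^C/K+K^C/H_2)$.

**Step 1: pass to counting measure.** In a Fourier coefficient of $\Psi_q$, replace $t$ by $t+(\sigma+\sigma')y_2$ and average over integers $\sigma,\sigma'\in[1,KH_2]$. The character splits into a function of $\sigma$ times a function of $\sigma'$, so (T2) removes it. This gives
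$$U(\Theta)^4\ll\mathbb E^*\,\square(L(q,y,N)).$$
Here $\square(L)\ge0$ is the $2^k$th power of the box norm of the function $(s_l)\mapsto\Theta(T_{\sum s_le_{j_l}}L)$ on the integer points of $\prod_l[1,KH_{j_l}]$. We used positivity to replace $t$ modulo $q$ by $N\in(M,2M]$.

If $\square(L)\ne0$, then $Q/2\le\det L\le4Q$ and $\lambda(L)\gg K^{-C}$. Such an $L$ arises from at most four values of $q$. For each of them, $(N,-y)/q$ is a point of the dual lattice of $L$. It lies in a box whose sides, in the dual normalized coordinates, are $\gg H_1K^{-C}\ge M^c$. By (T1) there are $O(MQ^{1-d}\prod Y_j)$ such points. Thus $L$ has probability $O(Q^{-d})$.

Since integer shifts $T_s$ preserve $\mu_\varnothing$, we obtain
$$U(\Theta)^4\ll Q^{-d}\,\mathbb E_x\int\prod_{\omega\in\{0,1\}^k}\Theta(T_{a_\omega}L)\,d\mu_\varnothing,\qquad a_\omega=\sum_l\omega_lx_le_{j_l}.\tag{13}$$
The $x_l$ are independent, and each is the difference of two independent uniform integers in $[1,KH_{j_l}]$.

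The integrand is supported in $\mathcal K$ and is $(u^*,K^C)$-Lipschitz in row 2. By Lemma 8, we may replace $\mu_\varnothing$ by $\mu_{\{2\}}$ with negligible error.

**Step 2: turn all shifts into one direction.** Let $V_\sigma$ add $\sum_{j\ge3}\sigma_jh_j$ to the coordinate $h_2$. It preserves $\mu_{\{2\}}$, and
$$T_aV_\sigma=V_\sigma T_{a-(\sigma\cdot a)e_2},\qquad\sigma\cdot a=\sum_{j\ge3}\sigma_ja_j.$$
Take the $\sigma_j$ independent, each the difference of two independent uniform real numbers in $[0,H_2/(KH_j)]$. Then $\|V_\sigma-I\|_{u^*}\le1/K$.

Substitute $V_\sigma L$ for $L$ and use the Lipschitz property to drop the outer $V_\sigma$. With negligible error, the product in (13) becomes
$$\prod_\omega\Theta_\omega\big(T_{(\sum_l\omega_lx_l')e_2}L\big),\qquad\Theta_\omega=\Theta\circ T_{\sum_{l\ge4}\omega_lx_le_{j_l}}.$$
Here $x_l'=x_l$ for $l\le3$, and $x'_l=-\sigma_{j_l}x_l$ for $l\ge4$.

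Fix $x_4,\dots,x_k$. Discarding an event of probability $O(1/K)$, assume $|x_l|\ge H_{j_l}$ for these $l$. The $x_l'$ are now independent, and each is a difference of two independent identically distributed variables. The maps defining the $\Theta_\omega$ preserve $\mu_{\{2\}}$ and commute with the shifts in direction $e_2$. So the second inequality in (T2), followed by Hölder's inequality, bounds the integral by the same integral with every $\Theta_\omega$ replaced by $\Theta$.

In normalized coordinates, $T_{(tH_2/R)e_2}$ is the matrix $\mathsf n_t$ of (T5) acting on the first two coordinates. Put
$$\partial_{t_1,\dots,t_l}\Theta=\prod_{\omega\in\{0,1\}^l}\Theta\circ\mathsf n_{\omega\cdot t}.$$
It remains to bound
$$Q^{-d}\,\mathbb E_t\int\partial_{t_1,\dots,t_k}\Theta\,d\mu_{\{2\}}.\tag{14}$$
Each $t_l$ is the difference of two independent copies of a variable $\xi_l$. This variable is uniform on an interval, or on a segment of the grid $(R/H_2)\mathbb Z$, of length $\gg R/K\ge K^2$.

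**Step 3: shorten the ranges.** Put $W_l=K^{10^{l-k}}$ for $0\le l\le k$. Let $\xi_l'$ be an independent variable, uniform on the grid points in $[0,W_l]$. Replacing $\xi_l$ by $\xi_l+\xi_l'$ changes its law by $O(1/K)$ in total variation, so the error is negligible.

With the other $t_i$ fixed, the average over $t_l$ of the integral in (14) has the form $\|\mathbb E_{\xi_l}\,\Xi\circ\mathsf n_{\xi_l}\|_2^2$. Averaging contracts $L^2$. Hence replacing $\xi_l+\xi_l'$ by $\xi'_l$ can only increase (14). We make this replacement for every $l$.

Now $|t_l|\le K$, so the integrand is $(u^*,O(AK^2))$-Lipschitz in row 1. Since $R\ge K^8$, Lemma 8 lets us replace $\mu_{\{2\}}$ by $\mu_{\{1,2\}}$ with negligible error. By (12), it suffices to bound $\mathbb E_t|I_k|$ uniformly for $Q/2\le x\le4Q$, where
$$I_l=\int\partial_{t_1,\dots,t_l}\Theta\,d\nu_x.$$

**Step 4: use mixing.** The group $\mathrm{SL}_2(\mathbb R)$ acts on the first two normalized coordinates and preserves $\nu_x$. Its representation on the mean-zero functions in $L^2(\nu_x)$ is tempered.

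To see this, expand in Fourier series along the fibres $(\mathbb R^2/L')^{d-2}$. The zero frequency gives $L^2_0(\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z))$, which is tempered because the modular surface has no exceptional eigenvalues. Each orbit of nonzero frequencies gives $L^2(\mathrm{SL}_2(\mathbb R)/\Gamma)$, where the stabilizer $\Gamma$ is trivial or unipotent. This is tempered because $\Gamma$ is amenable.

The function $\partial_{t_1,\dots,t_{l-1}}\Theta$ has Lipschitz constant $O(AW_{l-1}^2)$ along rotations. So (T5) gives
$$|I_l|\le I_{l-1}^2+O\big(A^2W_{l-1}^4(1+|t_l|)^{-1/2}\big).$$
The grid spacing is at most one, so $\mathbb E(1+|t_l|)^{-1/2}\ll W_l^{-1/2}=W_{l-1}^{-5}$. Since $|I_l|\le1$, it follows that
$$\mathbb E_t|I_k|\ll|I_0|+A^2/W_0.$$

By the definition of $p(N_0)$, we have $\int\Phi^*d\nu_x=0$. Therefore
$$|I_0|\le\nu_x(\lambda<2/K_0)\ll K_0^{-2}RB/x\ll K_0^{-2}.$$
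The middle bound is the expected number of short vectors. It follows from Siegel's mean value formula for $L'$ and the uniformity of the other fibres.

Altogether,
$$U(\Theta)^4\ll K_0^{-2}+A^2/W_0+(AK_0)^C/K+K^C/H_2,$$
where $C$ does not depend on $c_0\le1/2$. Taking $c_0$ small enough proves (11), and hence (10).

## 7. Choice of parameters

Choose $C_2\ge6$ so that $A^{C_2}\le K<2A^{C_2}$ makes the second term of (10) $O(A^{-5})$. Then choose $C_3$ so that, for this $K$, the third term is $O(A^{-5})$ whenever $H_2>A^{C_3}$.

If some $H_j$ with $j\ge2$ exceeds $A^{C_3}$, relabel it as $H_2$. Then (10) proves (7).

Otherwise $B\le A^{rC_3}$. Then (9) proves (7) when $A^{C_4}\le K<2A^{C_4}$, for a sufficiently large $C_4\ge C_2$.

Finally, $C_1=r(3d+2)(C_4+1)$ satisfies the hypothesis of Lemma 7 in both cases. The choice of case, and hence of $\nu$, does not depend on $\Phi$ or $F$. This proves Proposition 4 and completes the proof of Theorem 1. ∎
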